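# Near-Optimal Coresets for Clustering in Planar and Excluded-minor Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A coreset for $k$-Median is a small reweighted subset of the data that preserves the cost of every $k$ centers up to a factor $1\pm\epsilon$. For graphs that exclude a fixed minor, the best known size is $\tilde O(k\epsilon^{-2})$, even in the planar case, and the known lower bound is $\Omega(k/\epsilon)$. We prove the upper bound $\tilde O(\min\{k\epsilon^{-3/2},k^2\epsilon^{-1}\})$ for every excluded minor, which settles the dependence on $\epsilon$ for fixed $k$. For planar graphs, and more generally for bounded genus or bounded treewidth, we prove $\tilde O(k/\epsilon)$, which is tight in both parameters up to logarithmic factors.

Our coresets come from discrepancy instead of sampling. The main step shows that distances in an excluded-minor graph, truncated at $1$, form a matrix of polylogarithmic factorization norm.

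## 1 Introduction

Let $d$ be the shortest-path metric of an edge-weighted graph $G=(V,E)$, and let $X\subseteq V$ be a data set with weights $w_x>0$. The $k$-Median cost of a set $C\subseteq V$ of at most $k$ centers is
$$\operatorname{cost}(X,C)=\sum_{x\in X}w_x\,d(x,C).$$
An *$\epsilon$-coreset* is a reweighted subset of $X$ whose cost is in $(1\pm\epsilon)\operatorname{cost}(X,C)$ for every such $C$. Its size is its number of points.

In general graphs the size must grow with $|V|$ [BBH+20]. Braverman, Jiang, Krauthgamer and Wu [BJKW21] showed that excluding a fixed minor removes this dependence, with size $\tilde O(k^2\epsilon^{-4})$. The dependence on $k$ was made near-linear in [CSS21]. The best bound we know of is $\tilde O(k\epsilon^{-2})$, due to Cohen-Addad, Draganov, Russo, Saulpic and Schwiegelshohn [CDR+25]. All these constructions sample, and a factor $\epsilon^{-2}$ is the usual price of sampling. The known lower bound, however, is only $\Omega(k/\epsilon)$ [BBH+20].

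**Question 1.1.** Do planar and excluded-minor graphs admit coresets of size $\tilde O(k/\epsilon)$?

### 1.1 Our Results

Let $k\ge1$ and $0<\epsilon<1/2$. In the following statements $\tilde O$ hides a power of $\log(k/\epsilon)$. The exponent and the constants depend on the graph class.

**Theorem 1.2 (Excluded-minor Graphs).** In every edge-weighted graph that excludes a fixed minor, every weighted data set has an $\epsilon$-coreset for $k$-Median of size $\tilde O(\min\{k\epsilon^{-3/2},\,k^2\epsilon^{-1}\})$.

**Theorem 1.3 (Bounded Genus or Treewidth).** If the graph has bounded Euler genus or bounded treewidth, the size is $\tilde O(k/\epsilon)$.

| Graph class | Previous [CDR+25] | This paper | Lower bound |
|---|---|---|---|
| Excluding a fixed minor | $\tilde O(k\epsilon^{-2})$ | $\tilde O(\min\{k\epsilon^{-3/2},k^2\epsilon^{-1}\})$ | $\Omega(k/\epsilon)$ |
| Planar, bounded genus | $\tilde O(k\epsilon^{-2})$ | $\tilde O(k/\epsilon)$ | $\Omega(k/\epsilon)$ |
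| Bounded treewidth | $\tilde O(k\epsilon^{-2})$ | $\tilde O(k/\epsilon)$ | $\Omega(k/\epsilon)$ |

**Tightness.** The lower bound already holds for the leaves of a large star. Placing the centers at the $k$ heaviest coreset points, or at $k$ leaves outside the coreset, gives the same true cost. Hence those $k$ points carry at most a $2\epsilon$ fraction of the coreset's weight, and the size is at least $k/(2\epsilon)$.

**What remains open.** For a general excluded minor we do not fully answer Question 1.1: a factor $\min\{k,\epsilon^{-1/2}\}$ remains. Also, our theorems are existence results, and we do not match the quasi-linear running time of [BJKW21].

### 1.2 Technical Contributions

**Size Reduction by Discrepancy.** We repeatedly give signs to half of the points, delete those of one sign, and double the weights of the others. The error is controlled by the factorization norm $\gamma_2$ of a distance matrix, which we bound by decomposing the graph into discs.

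**Level Curves.** In a disc of perimeter $1$ we draw about $1/\eta$ random level curves of differences of distances to the boundary. Planarity allows only about $\eta^{-2}$ crossings. Within a cell of the arrangement, all distances to the boundary are known to accuracy about $\eta$, up to a common shift. Each scale therefore contributes about $\eta\sqrt{\eta^{-2}}=1$ to $\gamma_2$.

**Apices and Vortices.** These destroy the bound on the number of distance patterns. We show that, within one cell, a shortest path that uses them passes through one of $O(1)$ vertices, which can be found by comparisons. Such terms cost only logarithmic factors.

**Far Centers.** Centers far from a cluster make the discs long, and this causes the loss in Theorem 1.2. On surfaces we avoid it by drawing only the curves that matter for a given center set.

### 1.3 Related Work

Coresets from discrepancy are classical; see [KL19], and [HHHW23] for Euclidean $1$-Median. We use the link to $\gamma_2$ from [MNT20]. The rings and the separation of scales in Section 3 follow [Che09, CSS21, CDR+25].

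Li and Parter [LP19] bounded the number of distance patterns to a face of length $\ell$ in an unweighted planar graph by $O(\ell^3)$. Fredslund-Hansen, Mozes and Weimann [FMW26] improved this to $O(\ell^2)$. Our Lemma 4.2 is a weighted, approximate counterpart, and its area argument is in the spirit of Ivanov [Iva11]. We also use interdigitating trees as in [BJKW21], Baker's layering, the spanning paths of Chazelle and Welzl [CW89], and Clarkson–Shor sampling.

## 2 Preliminaries

**Notation.** Graphs are connected and have positive edge lengths. The excluded minor is $K_h$ for a fixed $h\ge5$, and constants may depend on $h$. From now on, $n$ bounds the number of points and centers under discussion, and $\tilde O$ hides a power of $\log n$. Matrices have one column per point and finitely many rows. Ties for a nearest vertex are broken by a fixed order.

**Factorization Norm.** The norm $\gamma_2(M)$ is the least $g$ such that $M(i,x)=\langle u_i,v_x\rangle$ for vectors with $\|u_i\|\le g$ and $\|v_x\|\le1$. We use four standard facts [LSŠ08, MNT20].

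- **(N1)** $\gamma_2$ is a norm. It does not grow when rows or columns are deleted or repeated, it is submultiplicative under the entrywise product $\circ$, and it is at most the largest Euclidean norm of a row. An equality matrix $\mathbf 1[\alpha_x=\beta_i]$ has norm at most $1$. A comparison matrix $\mathbf 1[\alpha_x<\beta_i]$ has norm $O(\log n)$.
- **(N2)** Let $M_1,M_2,\dots$ be matrices on subsets of the columns, with each column in at most $q$ of them. Concatenating factorizations gives column vectors of norm at most $1$. For these, any signed sum of one row from each $M_l$, $l\in J$, has a row vector of squared norm at most $q\sum_{l\in J}\gamma_2(M_l)^2$.
- **(N3)** Suppose that for every distribution on the rows, $M$ is the expectation of a random matrix factored with $\|v_x\|\le1$ and $\mathbb E\|u_i\|^2\le g^2$, where $i$ is also random. Then $\gamma_2(M)\le g$. This follows from the trace-norm formula for $\gamma_2$.
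- **(N4)** In (N2), if there are $m$ matrices and $M_l$ has $N_l$ rows, then one sign vector $\sigma$ satisfies $\|M_l\sigma\|_\infty=O(\sqrt{q\log(2mN_l)})\,\gamma_2(M_l)$ for all $l$.

Fact (N4) is Banaszczyk's theorem [Ban98] applied to an intersection of slabs. That theorem states that vectors of norm at most $1$ have a signed sum in $5K$, for any convex body $K$ of Gaussian measure at least $1/2$.

**Simple Matrices.** A matrix is *additive* if it has the form $\alpha_x+\beta_i$. It is *simple* if it equals $\sum_l E_l\circ N_l$, where the $N_l$ are additive and the $E_l$ are $0/1$ matrices that partition the entries and satisfy $\sum_l\gamma_2(E_l)=\tilde O(1)$.

**Lemma 2.1.** Minima and differences of $O(1)$ simple matrices are simple. A simple matrix with entries in $[-B,B]$ has $\gamma_2=\tilde O(B)$.

*Proof.* Intersect the two partitions and, for a minimum, refine them by the comparison matrices $\mathbf 1[N_l<N'_{l'}]$. For the norm bound, replace $N_l$ by $-B+\int_{-B}^B\mathbf 1[N_l>t]\,dt$, which agrees with it on $E_l$. ∎

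**Regions of a Tree.**

**Lemma 2.2.** A tree with $n$ tokens on its nodes has a hierarchy of subtrees, called *regions*, of depth $O(\log n)$, starting from the whole tree. Every region $U$ with tokens has a *pivot* node $t$, and its children are the components of $U-t$. At most three edges leave any region.

*Proof.* If at most two edges leave $U$, take a centroid of its tokens. If three do, take the median of their ends in $U$, so that at most two leave each child. The number of tokens halves every two levels. ∎

## 3 Framework

We derive both theorems from two matrix bounds, which are proved in Section 4.

**Lemma 3.1 (Near Centers).** Let $G$ exclude a fixed minor, and let $R>0$. The matrix $\min\{d(x,C),R\}$, whose rows are the sets $C$ of size at most $j$, has $\gamma_2=\tilde O(R\sqrt j)$.

**Lemma 3.2 (Far Centers).** Let $G$ have bounded genus or treewidth. Let $A$ be a set of at most $n$ *roots*, and let each point $x$ be within distance $1$ of its nearest root $a(x)$. Let $m\le n^{O(1)}$. The matrix $d(x,C)-d(a(x),C)$, whose rows are the sets with $|C|\le j$ and $\sum_{a\in A}d(a,C)\le m$, has $\gamma_2^2=\tilde O(j+|A|+m)$.

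### 3.1 Iterative Size Reduction

**Lemma 3.3.** In an excluded-minor graph, a data set of $n>k$ points has an $\epsilon_n$-coreset of at most $3n/4$ points, where $\epsilon_n=\tilde O(\min\{(k/n)^{2/3},k^2/n\})$. For bounded genus or treewidth, $\epsilon_n=\tilde O(k/n)$.

*Proof.* Let $A$ be an optimal solution, and scale the weights so that its cost is $n$. Let $a(x)$ be the center of $A$ nearest to $x$, and let $W_a$ be the weight of the cluster of $a$. For any center set $C$, write $\kappa=\operatorname{cost}(X,C)\ge n$. The triangle inequality gives
$$\textstyle\sum_aW_a\,d(a,C)\le2\kappa.\tag{1}$$

Call $x$ *light* if $w_xd(x,A)\le4$ and $w_x\le4kW_{a(x)}/n$. At least half of the points are light. The *scale* of a light point is the power of two $r$ with $4\le w_xr<8$. It satisfies
$$d(x,A)\le r,\qquad 1/r\le kW_{a(x)}/n.\tag{2}$$

We find signs on the light points such that $|\sum_x\sigma_xw_xd(x,C)|\le\epsilon_n\kappa$ for all $C$. After negating $\sigma$ if necessary, the weights $(1+\sigma_x)w_x$ delete at least $n/4$ points.

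**The signs.** Put $P=n^4$. Below we name $\tilde O(n)$ matrices, with each point in $\tilde O(1)$ of them, and take $\sigma$ from (N4). Apart from some single rows, each matrix belongs to one scale $r$ and has rows indexed by sets of at most $j$ centers. We include one matrix for each power of two $j\le2k$, and likewise for the other parameters.

The rows we use are determined, up to $O(1/P)$ per entry, by the distances from their centers to $X\cup A$, capped at $2rP$ and rounded to multiples of $r/P$. A single center has only $n^{O(1)}$ such distance vectors. Indeed, attach pendant vertices to $X\cup A$ at all the rounding offsets, so that the vector is determined by the trace of one ball. Balls in $K_h$-minor-free graphs have VC-dimension below $h$ [BT15], so the Sauer–Shelah lemma applies.

We therefore apply (N4) to $n^{O(j)}$ representative rows. Every row then has discrepancy $\tilde O(\sqrt j\,\gamma_2)$, plus a negligible $O(n/P)$.

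**Outer points.** Call a light point *outer* if its scale exceeds $P/W_{a(x)}$, so that $w_x<8W_{a(x)}/P$. Replacing $d(x,C)$ by $d(x,C\cup A)$ changes it by at most $d(a(x),C)$. By (1), the total effect on outer points is $O(n\kappa/P)$.

The single row $w_xd(x,A)$ has discrepancy $\tilde O(1)$. What remains at scale $r$ is the row $w_x(d(x,C\cup A)-d(x,A))$. Up to $8/P$ per entry, it depends only on the centers with $r/P<d(c,A)\le2r$. Each center qualifies at $O(\log n)$ scales.

Attach to $x$ a pendant vertex $x'$ at distance $2r-d(x,A)$. The row becomes $w_x(\min\{d(x',C),2r\}-2r)$, so by Lemma 3.1 its discrepancy for $j$ centers is $\tilde O(j)$. The total over all scales is $\tilde O(k)$.

**Rings.** The other light points with a common root $a$ and scale $r$ form a *ring*. By (2), each root has $O(\log n)$ rings. Let $A_r$ be the set of roots with a ring at scale $r$. By (1) and (2),
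$$\textstyle\sum_r\sum_{a\in A_r}\bigl(1+d(a,C)/r\bigr)=\tilde O(k\kappa/n).\tag{3}$$
The weights of a ring form a single row, of discrepancy $\tilde O(1/r)$. By (3), we may subtract on each ring any constant in $[0,d(a,C)+r]$, at total error $\tilde O(k\kappa/n)$.

If $\kappa\ge n^2$, subtract $d(a,C)$. The remaining sum is at most $8n\le8\kappa/n$, and we are done. So assume $\kappa<n^2$. Then (1) and (2) give $d(a,C)\le2k\kappa r/n$ on every ring, and hence $d(x,C)\le rP$.

Order $C$ by farthest-first traversal, and call the distance from a center to its predecessors its *radius*. Let $C_r$ consist of the centers of radius above $r/P$ that lie within $2rP$ of $A_r$. Replacing $C$ by $C_r$ at scale $r$ changes the relevant distances by at most $r/P$.

At most $|A_r|$ members of $C_r$ have radius above $4rP$, because such centers are more than $4rP$ apart. Each radius lies in $(r/P,4rP]$ for only $O(\log n)$ scales. Hence $\sum_r|C_r|=\tilde O(k)$.

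**Bounded genus or treewidth.** Subtract $d(a,C_r)$ on each ring, and apply Lemma 3.2 with distances divided by $r$. Scale $r$ has discrepancy
$$\tilde O\Bigl(|C_r|+|A_r|+\textstyle\sum_{a\in A_r}d(a,C_r)/r\Bigr).$$
By (3), these sum to $\tilde O(k\kappa/n)$.

**The general case.** For a power of two $K\ge4$, split $d(x,C_r)$ into $\min\{d(x,C_r),Kr\}$ and $(d(x,C_r)-Kr)^+$. By Lemma 3.1, the first part has total discrepancy $\tilde O(Kk)$.

From the second part subtract its value at the root. The weighted entries are then at most $8$ in absolute value. They are nonzero only where $w_xd(x,C)\ge2K$, which holds for at most $\kappa/(2K)$ points. If $n_r$ of these have scale $r$, the Euclidean bound in (N1) gives discrepancy $\tilde O(\sqrt{|C_r|\,n_r})$. By Cauchy–Schwarz, the total error is
$$\tilde O\bigl(Kk+\sqrt{k\kappa/K}+k\kappa/n\bigr).$$
Taking $K=\Theta((n/k)^{1/3})$ gives $\tilde O((k/n)^{2/3}\kappa)$. Taking instead the least $K\ge2k\kappa/n+2$ makes the second part vanish, and gives $\tilde O(k^2\kappa/n)$. ∎

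*Proof of Theorems 1.2 and 1.3.* Start from an $(\epsilon/3)$-coreset of size $\operatorname{poly}(k/\epsilon)$ [BJKW21], so that all logarithms are $O(\log(k/\epsilon))$. Apply Lemma 3.3 while the size exceeds a threshold $n^*$. The sizes decrease geometrically, so the errors sum to $O(\epsilon_{n^*})$. The stated sizes are values of $n^*$ that make this at most $\epsilon/3$. ∎

## 4 Coresets

It remains to prove Lemmas 3.1 and 3.2. Both proofs cut a surface into discs and then count cells in each disc.

### 4.1 Discs and Level Curves

Triangulations may have parallel edges, but every face has three distinct corners. The next lemma is proved in Appendix A.

**Lemma 4.1 (Structural Lemma).** Let $T$ be a spanning forest of a triangulated closed surface of bounded genus, with $n$ tokens on its faces. There is a family of *pieces* (sets of faces), with each token in $O(\log n)$ of them, that has the following property.

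For every vertex set $Z$ meeting all trees of $T$, the tokens are covered by $O(|Z|\log n)$ disjoint pieces. Each of these forms a triangulated disc $D$, depending only on the piece, such that:

1. Its boundary consists of at most three paths of $T$ and at most three *exceptional* edges. A vertex of the surface may have several copies on the boundary.
2. Every interior vertex has all its edges in $D$. The interior vertices form pendant subtrees of $T$, which hang from the boundary paths and avoid $Z$.

Now let $D$ be a triangulated disc with edge lengths. For a vertex $u$ and a boundary vertex $s$, put $f_u(s)=d_D(u,s)$. Extend this to a point $z$ of a triangle, with barycentric coordinates $z_u$, by
$$f_z(s)=\min_u\bigl(f_u(s)+L(1-z_u)\bigr).$$
Here $u$ ranges over the corners and $L$ is a large constant. This is continuous and piecewise linear in $z$. For any given numbers $\ell_u$, and $L$ large enough, the function $\min_u(f_u+\ell_u)$ equals $f_z$ plus a constant for some $z$ inside the triangle.

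Choose boundary vertices $s_0,\dots,s_N$ in cyclic order, called *sources*. Here $N$ is a power of two, and consecutive sources may coincide. For a dyadic interval $I$ of indices, with end sources $p$ and $q$, let $\delta_I(z)=f_z(q)-f_z(p)$.

**Lemma 4.2 (Level Curves).**

1. Give weights $w$ to some of the sources, and suppose $s$ uniquely minimizes $f_z(s)+w(s)$ at $z$. Then it does so along a segment from $z$ to a corner, followed by a shortest path to $s$.
2. For almost every $\theta$, the set $\{\delta_I=\theta\}$ is empty or a single arc between boundary points. Along this arc, $f_z(o)-f_z(p)$ is monotone for every source $o$.
3. Fix intervals $\Theta_I$ of total length $\tau$ and independent offsets $\xi_I$, uniform modulo $\eta$. Draw the curves $\{\delta_I=\theta\}$ for $\theta\in\Theta_I\cap(\xi_I+\eta\mathbb Z)$. Let $b\in D$, and let $U$ be the set of $z$ for which $f_z-f_b$ varies by at most $\Lambda$ over the sources. In expectation there are at most $\tau/\eta$ curves, and $O(\tau\Lambda\eta^{-2}\log^3N)$ crossings in $U$.

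*Proof.* **Item 1.** Move $z$ straight towards a corner $u$ that attains $f_z(s)$. Then $f_z(s)$ decreases at least as fast as any other coordinate. By the triangle inequality, $s$ remains the unique minimizer at all vertices of a shortest path from $u$ to $s$, and hence on its edges.

**Labels.** Each triangle splits into polygons, inside which every $f_z(s)$ is attained by a unique corner. Call that corner the *label* of $s$. We need two facts.

*(A) The sources with label $u$ are cyclically consecutive.* Otherwise four sources in cyclic order have labels $u,v,u,v'$ with $v,v'\ne u$. Join each to its label by a shortest path, and add the edge $vv'$ if $v\ne v'$. By planarity, a path from $u$ shares a vertex $y$ with a path from, say, $v$. The first path gives $d_D(u,y)-Lz_u<d_D(v,y)-Lz_v$. The second gives the reverse inequality, a contradiction.

*(B) For any three sources $p,q,o$, the map $z\mapsto(f_z(q)-f_z(p),\,f_z(o)-f_z(p))$ takes almost every value at most once.* The map is degenerate where two of the three labels agree. Suppose it takes the same value at two points where the labels are distinct, and choose weights that make the three sources tie there. Moving from either point towards the label of a source enters the region where that source wins. By item 1, the three regions are connected and reach the boundary. Together with the two points and a point outside $D$, they give a planar model of $K_{3,3}$, which is impossible.

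**Item 2.** A generic level set is a disjoint union of arcs and closed curves. By item 1, both sides of it are connected and reach the boundary, so it is a single arc. By (B) and Fubini's theorem, $f_z(o)-f_z(p)$ takes almost every value at most once on the arc, and so is monotone.

**Item 3.** The number of curves is immediate. By the area formula, the expected number of crossings in $U$ is at most
$$\eta^{-2}\sum_{I\ne J}\int_{U\cap\{\delta_I\in\Theta_I,\ \delta_J\in\Theta_J\}}|d\delta_I\wedge d\delta_J|.$$
Consider one polygon. By (A), only $O(\log N)$ intervals have ends with different labels. The term for $I,J$ is nonzero only if their ends carry label pairs $\{u,v\}$ and $\{u,v'\}$ with $u,v,v'$ distinct. All nonzero terms are equal.

We claim that for one of the two intervals, the missing label occurs at an end of one of its dyadic ancestors. This is clear if they are nested. Otherwise, let $I_0$ be their least common ancestor. If the claim failed, both ends and the midpoint of $I_0$ would have label $u$, while each half of $I_0$ contains another label. This contradicts (A).

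So the sum is at most $O(\log^2N)$ times
$$\sum_I\sum_o\int_{U\cap\{\delta_I\in\Theta_I\}}\bigl|d\delta_I\wedge d\bigl(f_z(o)-f_z(p)\bigr)\bigr|,$$
where $o$ ranges over the $O(\log N)$ ends of ancestors of $I$. By (B), each integral is at most the area of its image, which is at most $2\Lambda|\Theta_I|$. ∎

### 4.2 Excluded-minor Graphs: Proof of Lemma 3.1

We use the following form of the Robertson–Seymour structure theorem.

**Theorem 4.3 ([DKMW12, Theorem 4]).** A $K_h$-minor-free graph has a tree decomposition $(V_t)$ with the following properties. The *torso* $G_t$ is obtained from $G[V_t]$ by completing each adhesion set $V_t\cap V_{t'}$ to a clique.

- There is a set $A_t$ of $O(1)$ *apices* such that $G_t-A_t$ is the union of a graph $G_0$, embedded in a surface of bounded genus, and $O(1)$ disjoint *vortices*.
- A vortex meets $G_0$ exactly in vertices $v_1,\dots,v_\nu$, which lie in this order around its own empty disc. It has a path decomposition $B_1,\dots,B_\nu$ of bounded width with $v_p\in B_p$.
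- Every adhesion set, minus $A_t$, is contained in a bag $B_p$, or in a vertex, an edge or a facial triangle of $G_0$.

We move vortices with $\nu\le3$ into $A_t$. Throughout, write $F=d(\cdot,C)$ and
$$F_t(x)=\min_{u\in V_t}\bigl(d(x,u)+F(u)\bigr).$$
The proof passes from the graph to a torso, then to a disc, and then to a cell.

#### Part I: Reduction to a Torso

Give each vertex a *home* node $t$ whose set $V_t$ contains it. Apply Lemma 2.2 with tokens at the homes of the points. Call a region *active* if it contains a token and the home of a center.

Let $U$ be active, with pivot $t$. We have $F(x)=F_t(x)$ if the home of $x$ is $t$, or lies in an inactive child whose only outgoing edge leads to $t$. There are at most three other inactive children. On each of them, $F$ is a minimum of $O(1)$ additive terms $d(x,u)+F(u)$, with $u$ in fixed adhesion sets. The same is true of $F_t$ on every child.

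Recursing into active children, we write $\min\{F,R\}$ as a signed sum of two kinds of rows:

- $O(j\log n)$ rows of simple matrices bounded by $R$, with $O(1)$ such matrices per region;
- for each active region $U$, the row $\min\{F_t,R\}$ on the points of $U$.

Suppose $j_U$ centers have homes in $U$. Then for $u\in V_t$ we have $F(u)=\min_c(d(u,c)+F(c))$, where $c$ ranges over $O(j_U)$ *sites* in $V_t$. The sites are the centers with home $t$ and the vertices of the adhesion sets that lead to other centers.

Since $\sum_Uj_U=O(j\log n)$, Lemma 2.1 and (N2) reduce the problem to the following bound: the matrix $\min\{F_t,R\}$, over rows with at most $j$ sites, has $\gamma_2=\tilde O(R\sqrt j)$.

#### Part II: Reduction to a Disc

Give every torso edge $uv$ the length $d(u,v)$. Let $S_x$ be $\{x\}$ if $x\in V_t$, and otherwise the adhesion set leading to $x$. Represent $x$ by a new vertex, joined to each $u\in S_x$ with length $d(x,u)$ and used only as the end of a path.

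Then $F_t(x)$ is the least *value*, $F(c)$ plus length, of a path from a site $c$ to $x$. Choose an optimal path, breaking ties by a fixed order on sites and then by generic secondary edge lengths. This ensures:

**(T)** Two chosen paths meet in a common subpath, if at all. Two for the same $C$ agree before any common vertex. Two for the same $x$ agree after any common vertex.

The matrix $F_0=\min\{R,\ \min_{a\in A_t}(d(x,a)+F(a))\}$ is simple. It equals $\min\{F_t,R\}$ unless the chosen path has value below $R$ and avoids $A_t$. In particular, we may discard points with $S_x\subseteq A_t$.

**Triangulation.** In each vortex disc, add the cycle $v_1\cdots v_\nu$, called the *rim*, and a *hub* joined to it by *spokes*. Add further vertices and edges to triangulate the surface, keeping the facial triangles. All new edges are very long.

Each point $x$ is of one of two kinds. A *face point* has $S_x\setminus A_t$ among the corners of a face without a hub, and its token goes on that face. A *vortex point* has $S_x\setminus A_t\subseteq B_p$, and its token goes on a face at $v_p$.

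**Windows.** Let *depth* be distance from a fixed vertex of $G_0$, in the graph with the apices deleted and the new edges added. A *window* consists of the points with depth in $[iR,(i+1)R)$. A vertex of $G_t-A_t$ is *live* for this window if its depth lies in $((i-1)R,(i+2)R)$. Apex-free paths of length below $R$ to the window use only live vertices. Each site is live for at most three windows, and in a window without live sites the row equals $F_0$.

Define a forest $T$ as follows. Rim vertices are children of their hub. Every other surface vertex, except the hubs and the fixed vertex, points along a shortest path to the fixed vertex.

Apply Lemma 4.1 in each window with live sites. Let $Z$ contain the fixed vertex, the hubs, and the vertices $v_1,v_\nu$ of each rim. Add the live sites in $G_0$, and for every other live site add one $v_p$ whose bag contains it. Altogether a row uses $O(j\log n)$ pieces. By (N2), applied to $\min\{F_t,R\}-F_0$, it suffices to show that $\min\{F_t,R\}$ has $\gamma_2=\tilde O(R)$ on one piece $D$, over the rows that use it.

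#### Part III: Cells

The disc $D$ contains at most three copies of hubs, all on its boundary. The triangles at such a copy form a *fan*. The two ends of its rim are on $\partial D$. Its other rim vertices are interior, and we call them *positions*. Let $D^-$ be $D$ with the fans removed but their rims kept.

The *gates* are the apices and the vertices in the bags of the $O(1)$ rim vertices on $\partial D$.

Assign lengths in $D$ as follows.

- A non-exceptional edge of $G_0$ between live vertices is *kept*, with its length.
- Any other boundary edge has length $R$ if it has a live end, and negligible length otherwise.
- The remaining edges are very long. Interior spokes are so long that no shortest path uses them.

Depth changes at unit rate along $T$, apart from spokes, so the perimeter is $O(R)$. A path in $D$ of length below $R$ from a live vertex is a path of the torso.

For a face point put $f_x=\min_u(f_u+\ell_u)$ over the corners of its face, where $\ell_u=\min\{d(x,u),R\}$ for $u\in S_x$ and $\ell_u=R$ otherwise. Let $z(x)$ be a point inside the face such that $f_{z(x)}-f_x$ is constant. For a vortex point put $z(x)=v_p$.

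Choose $O(n)$ sources so that every boundary vertex is within $R/n$ of one. Let $\Theta_I$ be the whole range of $\delta_I$. Then Lemma 4.2 applies with $\tau=O(R\log n)$, $\Lambda=O(R)$ and $U=D$. Use the scales $\eta=R,R/2,\dots$ down to about $R/n$, with common offsets, so that the families of curves are nested.

The *cells* at scale $\eta$ are the components of $D^-$ minus the curves. A curve crosses a rim at most twice. Otherwise its two sides would alternate along the rim, although by item 1 of Lemma 4.2 each is connected outside the fan. So the number of cells is $O(1+\#\text{curves}+\#\text{crossings})$.

Fix offsets for which this number is $\tilde O((R/\eta)^2)$ at all scales, and no $z(x)$ lies on a curve. Inside a cell each $\delta_I$ varies by at most $\eta$. Hence $f_z(s)-f_z(s_0)$ varies by $O(\eta\log n)$, for every boundary vertex $s$.

**Claim 4.4.** On the points $x$ with $z(x)$ in a cell $\Gamma$ of scale $\eta$, the matrix $\min\{F_t,R\}$ is within $O(\eta\log n)$ of a simple matrix, entrywise.

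The claim finishes the proof. Telescope these approximations over the scales, starting from zero. On each cell of scale $\eta$, the difference between consecutive approximations is simple and bounded by $\tilde O(\eta)$. By Lemma 2.1 and (N2), this scale contributes $\tilde O(\eta)\cdot\tilde O(R/\eta)=\tilde O(R)$. The final remainder has entries $\tilde O(R/n)$ and is handled by (N1).

#### Part IV: Proof of Claim 4.4

We take the minimum of $O(1)$ simple matrices. Up to the permitted error, each is an upper bound on $\min\{F_t,R\}$, and for each entry one of them is tight. We include the constant $R$ and the terms $d(x,y)+F(y)$ for the gates $y$.

**Routes and stems.** Consider a chosen path of value below $R$ that avoids the gates, and trace it backwards from $x$. Until it meets $\partial D$, it stays in the interior of $D$ and in the parts of the vortices between the end bags of a fan. These contain no live site, so it does meet $\partial D$. Its *route* is the part from that boundary vertex to $x$.

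A route consists of *steps*: kept edges, jumps, and, for a face point, a last segment drawn from a corner to $z(x)$. A *jump* is a subpath inside a vortex from one rim vertex to the next one visited. Each arrival at a rim vertex along an edge of $D$ is followed by a trivial jump from that vertex to itself. For a vortex point, the last jump is deemed to end at $z(x)$.

A jump *covers* the positions between its ends, inclusive. It meets the bag of every position it covers. The *stem* of a route is the shortest initial sequence of steps that reaches $\Gamma$.

**Stems without jumps.** View kept edges as segments. If $z$ is a vertex of $G_0$ or lies on a kept edge, then $f_z$ is, up to a constant, the distance function $f_y$ of a point $y$ of that vertex or edge. Let $y$ range over these points for $z\in\Gamma$, and over $x$ itself if it is a face point. Let $s$ range over the live boundary vertices. The quantity
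$$\inf_{s,y}\bigl(F(s)+f_y(s)+d(y,x)\bigr)$$
is at least $\min\{F_t(x),R\}$, and it equals $F_t(x)$ when the stem has no jump.

We have $f_y(s)=f_y(s_0)+\phi(s)\pm O(\eta\log n)$ for a function $\phi$ that depends only on $\Gamma$. So the quantity is additive up to the permitted error.

**Stems with jumps.** Removing the hubs splits $\partial D$ into at most three parts. Fix the part $Q$ on which the stem starts, and number all positions in boundary order starting from $Q$.

A simple curve in $D^-$ between two positions, extended by their spokes, cuts off from $Q$ a *pocket* containing the positions between them. Similarly, a curve from $Q$ to a position, extended by its spoke, separates the smaller positions from the larger ones. A route changes sides only by meeting the curve or by a jump that covers an end of it. We draw three consequences.

*(i) For each $x$ there are two positions such that every stem for $x$ has a jump covering one of them.*

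The *tail* of a stem runs from the end of its last jump to a point of $\Gamma$. Let $p\le p'$ be the extreme starting positions of tails for $x$, over all rows. If $p=p'$ we are done. Otherwise these two tails and $\Gamma$ contain a curve from $p$ to $p'$.

Suppose a stem for $x$ has no jump covering $p$ or $p'$. Its last jump starts in the pocket, so the stem meets the curve before that jump. It cannot meet $\Gamma$ so early. If it met one of the two tails, then by (T) it would follow that tail to $\Gamma$ without jumping. Both cases are impossible.

*(ii) For each $C$ there are two positions such that every stem for $C$ has a jump covering one of them.*

The *head* of a stem is its part before the first jump. It avoids $\Gamma$, so $\Gamma$ lies on one side of it. Among the heads for $C$ that have $\Gamma$ on the larger side, take one with the largest end $q$.

A stem with a head of this kind either starts a jump at $q$, or must later cross that extreme head. By (T), it cannot meet that head after its first jump. So one of its jumps covers $q$. Heads of the other kind are symmetric.

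*(iii) For each position $m$ there is a set $Y_m$ of $O(1)$ vertices that meets every stem whose jumps cover both a position at most $m$ and a position at least $m$.*

Put $B_m$ into $Y_m$. Any stem still to be handled has an *arc*, that is, a path in $D^-$ between consecutive jumps on opposite sides of $m$. Arcs avoid $\Gamma$, and have no vortex vertex except at their ends. By symmetry, consider arcs directed from some $p<m$ to some $p'>m$.

Choose stems $\pi_1,\dots,\pi_e$ greedily. Among the stems not yet met by $Y_m$, take one whose arc $(p_i,p_i')$ has the smallest $p_i$, and add $B_{p_i}\cup B_{p_i'}$ to $Y_m$.

Let $i<l$. Then $p_i<p_l<p_i'$, so $\pi_l$ meets the arc of $\pi_i$ before reaching $p_l$. It avoids the ends of that arc, so by (T) the two stems meet only inside the arc. In particular they share no vortex vertex. From $p_l$ onwards, $\pi_l$ is disjoint from $\pi_i$ and stays in the pocket of its arc. Hence $\Gamma$ lies in the pocket of $\pi_i$ for every $i<e$.

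Each $\pi_i$ with $i<e-1$ therefore enters the pocket of $\pi_{e-1}$ without meeting its arc. So it uses a vertex of the two bags chosen for $\pi_{e-1}$. These vertices are distinct for different $i$, and thus $e=O(1)$.

**The remaining terms.** Select one position $p(x)$ from (i) and one position $q(C)$ from (ii), in each of the four possible ways. Build a balanced search tree on the values $p(x)$. Let $m$ be the last common node of the searches for $p(x)$ and $q(C)$. It lies between them, inclusive. Consider the matrix
$$\min_{y\in Y_m}\bigl(d(x,y)+F(y)\bigr).$$
The event that $m$ has a given depth is a difference of two equality matrices. On that event, $m$ is determined by $x$ alone and also by $C$ alone. So this matrix is simple. It is at least $F_t$, and by (i)–(iii) one of these $O(1)$ matrices is tight for every stem with a jump.

This proves Claim 4.4 and Lemma 3.1. ∎

### 4.3 Bounded Genus and Treewidth: Proof of Lemma 3.2

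**Bounded treewidth.** Apply Lemma 2.2 to a binary tree decomposition, with homes as above. Call a region active if it contains a token and the home of a vertex of $A\cup C$. The points split among $O((j+|A|)\log n)$ pivots and inactive regions.

In each part, all shortest paths to $A$ and to $C$ pass through $O(1)$ fixed vertices. So its points have $O(1)$ different roots, and for each root the entries form a simple matrix bounded by $1$. Now apply Lemma 2.1 and (N2).

For bounded genus we treat a single disc, then a group of roots, and finally all roots. The first lemma allows boundary paths of arbitrary length.

**Lemma 4.5.** Let $D$ be a triangulated disc whose points lie within distance $O(1)$ of a vertex $b$. Fix $O(1)$ directed boundary paths, called *sides*, that are disjoint except for their ends. Let $\ell$ denote arc length along a side, and assume $f_b-\ell$ varies by $O(1)$ on each side.

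Let $M$ have entries $O(1)$ in absolute value, and rows of the form $x\mapsto\min_s(w(s)+f_x(s))$. Here $s$ ranges over the sides and $w$ is $1$-Lipschitz along each side. Then $\gamma_2(M)=\tilde O(1)$.

*Proof.* On each side, $\phi_x=f_x-\ell$ is nonincreasing and varies by at most a constant $B$. The function $\psi=w+\ell$ is nondecreasing, and we minimize $\phi_x+\psi$. Capping $\psi$ at $B$ above its first value does not change the minimum.

For each $x$ and each multiple of $1/n$, keep the first vertex at which $\phi_x$ is at most that multiple. Restricting to these $O(n^2)$ vertices changes each entry by at most $1/n$. Take them as sources. Repeat some of them so that each side fills a dyadic *block* of indices, with $O(1)$ blocks in total, including filler blocks between sides.

**The curves of a row.** For a whole block, let $\Theta_I$ be the range of $\delta_I$ over the points. It has length $O(1)$.

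For a smaller interval $I$ within a side, let $\Delta_I(x)\ge0$ be the drop of $\phi_x$ across $I$. It equals $\pm\delta_I(x)$ plus a constant. Let $H_I$ be the rise of $\psi$ across the parent of $I$, and let $\Theta_I$ correspond to $0\le\Delta_I\le H_I$. All other $\Theta_I$ are empty. The total length is $O(\log n)$.

Draw the curves at scales $\eta=1,1/2,\dots$ down to about $1/n$, with common random offsets. Two points are in the same *class* if no curve separates them.

Put $M'(x)=M(x)-f_x(s_0)+f_b(s_0)$. Then $\gamma_2(M-M')=O(1)$. We claim that $M'$ varies by $O(\eta\log n)$ on a class.

Let $x,y$ be in one class, and let $s$ be optimal for $x$, on a side with last source $e$. Decompose $[s,e]$ into maximal dyadic intervals. Either this is the whole block, and the claim follows from the curves of the blocks, or the parent of each interval contains $s$. In the latter case,
$$\bigl|\min\{\Delta_I(x),H_I\}-\min\{\Delta_I(y),H_I\}\bigr|\le\eta\quad\text{for each interval }I.$$
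If $\Delta_I(y)>H_I$ for some $I$, take the last such interval and let $q$ be its last source. Then $\Delta_I(x)\ge H_I-\eta\ge\psi(q)-\psi(s)-\eta$, so $q$ is optimal for $x$ up to $\eta$. If there is no such interval, put $q=s$.

In both cases $\Delta_I(y)\le\Delta_I(x)+\eta$ on all intervals between $q$ and $e$. The curves of the blocks determine $f(e)-f(s_0)$ up to $O(\eta)$. Using $q$ for $y$ thus gives $M'(y)\le M'(x)+O(\eta\log n)$, and the claim follows by symmetry.

**Counting classes.** We claim that any $K$ rows together create $\tilde O(K\eta^{-2})$ classes in expectation.

Walk from a point to $b$ along a shortest path, stopping at the first curve. This shows that every class, except that of $b$, appears next to a curve at a location $z$ with $\|f_z-f_b\|_\infty=O(1)$ after a shift. By monotonicity along the curve, $f_z-f_b$ varies by $O(1)$ over the sources on the whole subarc between the first and last such locations. Along this subarc, the adjacent classes change only at crossings. Lemma 4.2, with $\tau=O(K\log n)$ and $\Lambda=O(1)$, gives the claim.

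**Ordering the points.** Fix a distribution on the rows, as in (N3). Given the offsets, let $\lambda$ be the least number such that $K$ random rows create at most $\lambda K$ classes in expectation, for every power of two $K\le n$. Then $\mathbb E\lambda=\tilde O(\eta^{-2})$. We now follow [CW89].

Take any $n'\ge4\lambda$ points and a power of two $K\in(n'/8\lambda,\,n'/4\lambda]$. With probability at least $3/4$, the $K$ rows leave two of these points in one class. With probability at least $1/2$, they separate every pair that a single random row separates with probability at least $3\ln n/K$. So some pair is separated with probability $O(\lambda\log n/n')$. This is trivially true also for $n'<4\lambda$.

Repeatedly join such a pair and discard one of its points. This builds a spanning tree. In its depth-first order, a random row separates $O(\lambda\log^2n)$ consecutive pairs in expectation.

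Finally, approximate $M'$ at each scale by its value at a representative of each class, and telescope from zero. The difference at scale $\eta$ is bounded by $\tilde O(\eta)$. In the above order it is a step function with $\tilde O(\eta^{-2})$ steps in expectation. Expanding its constant stretches into dyadic intervals gives a row vector of expected squared norm $\tilde O(1)$. The final remainder has entries $\tilde O(1/n)$. Summing over scales and applying (N3) completes the proof. ∎

**Lemma 4.6.** Let $G$ have bounded genus, let $R\ge1$, and consider the points whose roots lie in $A'\subseteq A$. Index rows by pairs $(C,A'')$, where $|C|\le j$ and $A''\subseteq A'$ consists of roots within $2R$ of $C$. The matrix
$$\bigl(d(x,C)-d(a(x),C)\bigr)\,\mathbf 1[a(x)\in A'']$$
has $\gamma_2^2=\tilde O(j+R|A'|)$.

*Proof.* Triangulate the surface using very long edges. Apply Lemma 4.1 to the shortest-path forest from $A'$, with $Z=A'$. This gives $\tilde O(|A'|)$ discs with disjoint interiors, and each disc meets at most three trees.

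Fix a disc $D$ and one of its roots $a$. By (N2), it suffices to obtain squared norm $\tilde O(R+j_D)$ on their common points, for rows with $a\in A''$ and with $j_D$ centers in the interior of $D$.

The boundary vertices of $D$ within distance $2R+2$ of $A'$ can be partitioned into $O(R)$ disjoint paths of length at most $1$, called *segments*. Add $a$ as a trivial segment if it is not already covered. Form a second spanning forest of the surface from the segments, letting every other vertex point along a shortest path to $a$.

Apply Lemma 4.1 to this forest. Let $Z$ consist of the ends of the segments and the $j_D$ centers. A row uses $\tilde O(R+j_D)$ discs $D'$, and none has a segment vertex in its interior. It remains to bound $\gamma_2$ by $\tilde O(1)$ on one disc $D'$.

A shortest path from a point $x$ to $C$ has length at most $2R+1$. So it meets a segment or ends at one of the $j_D$ centers. In either case it meets $\partial D'$, and
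$$d(x,C)=\min_{s\in\partial D'}\bigl(f_x(s)+d(s,C)\bigr).$$
The vertices of $\partial D'$ lie on $O(1)$ sides. Each side is either part of a segment or *radial*, meaning part of a shortest path directed away from $a$.

Following the forest from $x$, we meet a side at a vertex within distance $1$ of $a$. Hence $x$ is within distance $2$, in $D'$, of the first vertex $b$ of a side, where $d(a,b)\le2$. Split the points into $O(1)$ sets according to $b$.

On a radial side, $f_b(s)-d(a,s)$ is nonincreasing and at least $-2$. If $s$ is optimal for $x$, then
$$f_x(s)+d(s,C)=d(x,C)\le1+d(a,s)+d(s,C),$$
so $f_b(s)-d(a,s)\le3$. We may therefore shorten each radial side to the suffix on which this inequality holds. That suffix does not depend on $C$.

Now $f_b-\ell$ varies by $O(1)$ on all sides, and Lemma 4.5 applies with $w(s)=d(s,C)-d(a,C)$. ∎

*Proof of Lemma 3.2 for bounded genus.* For a power of two $R\ge2$, say that a root has *type* $R$ if $R<d(a,C)\le2R$. The remaining roots have type $1$. There are $O(\log n)$ types, and we bound separately the part of the matrix that belongs to each. For $R\le40\ln n$, use Lemma 4.6 with $A'=A$.

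For larger $R$, give each root an independent exponential shift $\zeta_a$ of rate $\beta=12\ln n/R$. Assign each vertex $v$ to the root minimizing $d(v,a)-\zeta_a$. The resulting clusters are connected. A ball of radius $\rho$ meets more than $t$ clusters with probability at most $(1-e^{-2\beta\rho})^t$. This is [MPVX15, Lemma 2.2], whose proof applies to any set of cluster centers.

Keep a root if its unit ball lies in one cluster. This has probability at least $1/2$. Multiply the columns of its points by the reciprocal of this probability, and set the columns of unkept roots to zero. The expectation is the original matrix, so we may use (N3). The kept roots of one cluster form a *group*.

For a fixed row, the following two statements hold with probability $1-O(1/n)$.

- All shifts are at most $R/4$, so every group has diameter at most $R/2$.
- For every root of type $R$ and each of its points, the shortest path to the nearest center meets at most $t=O(\log^2n)$ clusters. To see this, cover the path by $O(\log n)$ balls of radius $1/\beta$.

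If either fails, we use the trivial factorization, of squared norm $O(n)$. Assume both hold.

Call a group *relevant* if it contains a root of type $R$. All its roots are then farther than $R/2$ from $C$. So the relevant groups contain at most $2m/R$ roots in total. For a relevant group $g$, let $C_g$ be the set of centers nearest to its type-$R$ roots and to their points. By Lemma 4.6 and (N2), the row has squared norm
$$\tilde O\Bigl(\sum_g\bigl(|C_g|+R|g|\bigr)\Bigr)=\tilde O\Bigl(m+\sum_g|C_g|\Bigr).$$

It remains to count the pairs $(g,c)$ with $c\in C_g$. Each has a path from the cluster of $g$ to $c$ that lies in the Voronoi cell of $c$ and meets at most $t$ clusters. Sample the relevant clusters independently with probability $1/t$. A pair *survives* if the cluster of $g$ is the only sampled one on its path, which has probability $\Omega(1/t)$.

Contract every sampled cluster. For each center outside them, contract its component in its Voronoi cell with the sampled clusters removed. At most $j$ pairs have $c$ inside the cluster of $g$. All other surviving pairs are distinct edges of the resulting minor. This minor has bounded genus and $O(j+m)$ vertices, and so $O(j+m)$ edges. Hence $\sum_g|C_g|=O(t(j+m))$, as required. ∎

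**Remark 4.7.** Lemma 4.5 needs the points of a disc to be close to one base vertex inside that disc. An apex can put points close to a root while they are scattered over the surface. This is the main reason our proof of Theorem 1.3 does not extend to every excluded minor.

## Appendix A: Proof of Lemma 4.1

The complement of $T$ in the surface is connected, so the duals of the non-forest edges contain a spanning tree $T^*$ on the faces. Suppose $T$ has $c$ trees and the Euler genus is $g$. By Euler's formula, exactly $c+g-1$ non-forest edges are not used by $T^*$. Apply Lemma 2.2 to $T^*$, and let the pieces be its regions and its single pivot faces.

Given $Z$, mark one face at each vertex of $Z$, and both faces at each unused edge. Since $c\le|Z|$, there are $O(|Z|)$ marks. Take the pivots of all regions that contain a mark and a token, together with the unmarked children of those regions. The tree $T^*$ has degree at most three, so these are $O(|Z|\log n)$ disjoint pieces, and they cover the tokens. A single face has the required form, with three exceptional edges.

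For an unmarked region, glue its faces along its edges of $T^*$ to obtain a triangulated polygon. Its sides are edges of $T$, apart from at most three exceptional edges where $T^*$ leaves the region. Between consecutive exceptional edges, the boundary follows a contiguous part of the tour around one tree of $T$.

Glue together the two traversals of each edge that occurs twice in such a part. These pairs are nested, so the result is again a disc, and what remains of the part is a simple path of $T$. The vertices that become interior form pendant subtrees hanging from this path. All faces at such a vertex belong to the region, which is unmarked, so the vertex is not in $Z$. ∎
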